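\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{Gaussian polygons and weighted Tur\'an bounds\\ for Ramsey-Tur\'an densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\varrho_p(q)$ be the largest asymptotic edge density of $K_q$-free graphs in which every linear-sized vertex set contains a $K_p$. Erd\H os, Hajnal, Simonovits, S\'os and Szemer\'edi predicted a value $\varrho_p^\star(q)$ for it. We prove that $\varrho_p(q)\ge\varrho_p^\star(q)$ for all $p$ and $q$, with equality if $p\le 8$ or $q\equiv 0,1,2,3,4\pmod p$. In particular, $\varrho_3(6)=1/3$. The lower bound comes from Bollob\'as-Erd\H os type graphs of density above $1/2$, and the upper bound from a weighted Tur\'an theorem. We also show that $\varrho_p(q)=1-p/q+o(1)$ as $p\to\infty$.
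\end{abstract}
\emph{Keywords: Ramsey-Tur\'an, weighted Tur\'an, Bollob\'as-Erd\H os graph, Wiener chaos.}

\section{Introduction}
\subsection{Ramsey-Tur\'an theory}
The extremal graphs in Tur\'an's theorem have independent sets of linear size. Ramsey-Tur\'an theory asks how many edges survive when such sets are forbidden. Write $\alpha_p(G)$ for the largest size of a vertex set of $G$ spanning no $K_p$, and $RT_p(n,K_q,m)$ for the largest size of a $K_q$-free graph $G$ on $n$ vertices with $\alpha_p(G)\le m$. The \emph{Ramsey-Tur\'an density}, which exists by~\cite{EHSSS}, is
\[
\varrho_p(q):=\lim_{\eps\to0}\lim_{n\to\infty}\frac{RT_p(n,K_q,\eps n)}{\binom n2}.
\]
Throughout, $q>p\ge2$. The case $p=2$ was solved in a series of papers~\cite{ES,Sz,BE,EHSS}, with the geometric graph of Bollob\'as and Erd\H os~\cite{BE} as the key construction. For general $p$, Erd\H os, Hajnal, Simonovits, S\'os and Szemer\'edi proposed an extremal structure, which leads to the following formula.

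\begin{conjecture}[\cite{EHSSS}]\label{conj}
If $q=pt+\ell+1$ with $t\ge1$ and $0\le\ell<p$, then $\varrho_p(q)$ equals
\[
\varrho_p^\star(q):=1-\frac1{t+F(\ell)},\qquad\text{where}\quad F(\ell):=\frac{\ell}{2p-\ell}.
\]
\end{conjecture}

The proposed graph has $t+1$ sparse parts. One pair of parts has density $\ell/p$ and spans no $K_{p+\ell+1}$, and all other pairs are complete. The conjecture was proved in~\cite{EHSSS} for $\ell=0$, as was the upper bound for $t=1$ and $\ell\le4$. The same paper singled out $\varrho_3(5)$ and $\varrho_3(6)$ as central open cases.

Balogh and Lenz~\cite{BL} constructed suitable pairs whose densities are powers of $1/2$. Liu, Reiher, Sharifzadeh and Staden~\cite{LRSS} used complex spheres to obtain the required pair whenever $\ell\le p/2$, which gave $\varrho_3(5)=1/6$. They also proved the conjecture for $\ell=1$ and $p\in\{3,4\}$, and disproved it in general, for instance at $(p,q)=(16,22)$. Using flag algebras, Balogh, Brada\v c and Lidick\'y~\cite{BBL} added the upper bounds
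\begin{equation}\label{eq:BBL}
\varrho_4(11)\le\frac47,\qquad \varrho_5(12)\le\frac{10}{19},\qquad \varrho_6(12)\le\frac5{12},\qquad \varrho_6(14)\le\frac{12}{23}.
\end{equation}
To our knowledge the required pair was not known to exist for any $p/2<\ell<p$. For example, $\varrho_3(6)$ was only known to lie between $1/4$ and $1/3$.

Our main result is that the conjectured construction always exists.

\begin{theorem}\label{thm:lower}
For all $q>p\ge2$ we have $\varrho_p(q)\ge\varrho_p^\star(q)$.
\end{theorem}

We prove a matching upper bound in a range that includes all four cases of~\eqref{eq:BBL}. The proof uses no computer calculation.

\begin{theorem}\label{thm:exact}
If $p\le8$, or if $q\equiv0,1,2,3$ or $4\pmod p$, then $\varrho_p(q)=\varrho_p^\star(q)$.
\end{theorem}

For large $p$ we determine the density asymptotically.

\begin{theorem}\label{thm:large}
For every $\eps>0$ there is $p_0$ such that $1-p/q-\eps\le\varrho_p(q)\le1-p/q$ whenever $q>p\ge p_0$.
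\end{theorem}

Thus the conjecture can fail by a constant: $\varrho_{2r}(3r)\to1/3$ as $r\to\infty$, whereas $\varrho^\star_{2r}(3r)\to1/4$. We do not determine $\varrho_p(q)$ exactly for all $p$ and $q$. In particular, the formula fails for some $q\equiv6\pmod p$ by~\cite{LRSS}, and we leave open whether it always holds for $q\equiv5\pmod p$.

Here is the idea behind Theorem~\ref{thm:lower}. As in~\cite{LRSS}, vertices are complex vectors, and adjacency between the two parts depends on the argument of their inner product. In~\cite{LRSS}, a $K_p$ inside a part consists of the $p$ rotations of a vector, each with its own small error. In one of our parts all $p$ errors are \emph{equal}, so the clique is a nearly regular polygon on a complex line passing close to the origin. Convexity then forces the necessary non-edges. The main work is to find such a polygon in every set of positive measure.

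\subsection{Weighted Tur\'an problems}
As in~\cite{EHSSS,LRSS,BBL}, the regularity lemma turns the upper bound into a problem on weighted graphs. We record the \emph{missing} density of each pair. A \emph{weighted clique} is a symmetric matrix $W=(w_{ij})$, indexed by a finite vertex set $V$, with $w_{ii}=1$ and $0\le w_{ij}<1$ for $i\ne j$. Put
\[
\kappa(W):=\max_{y\ge0}\Big(2\sum_iy_i-y^\intercal Wy\Big).
\]
By scaling, $1/\kappa(W)$ is the minimum of $x^\intercal Wx$ over probability vectors $x$.

\begin{definition}
Fix $p$, a vertex $j$ and a set $S\subseteq V\setminus\{j\}$. Start with $c=p$, and for each $i\in S$ in turn replace $c$ by $\lceil c(1-w_{ij})\rceil=c-\lfloor cw_{ij}\rfloor$. Let $s(j,S)$ be the largest final value over all orders of $S$. Define
\[
\omega_p(W):=\max_\prec\sum_{j\in V}s\big(j,\{i:i\prec j\}\big),
\]
where the maximum is over linear orders of $V$.
\end{definition}

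This is the order of the clique that the greedy embedding of~\cite{LRSS,BBL} finds in the corresponding clusters.

\begin{theorem}\label{thm:weighted}
Let $t\ge1$ and $0\le\ell<p$, and suppose that $p\le8$ or $\ell\in\{0,1,2,3,p-1\}$. If $\omega_p(W)\le pt+\ell$, then $\kappa(W)\le t+F(\ell)$.
\end{theorem}

Section~\ref{sec:weighted} proves Theorem~\ref{thm:weighted}, and Section~\ref{sec:gauss} finds the polygons. Theorems~\ref{thm:lower}--\ref{thm:large} are proved in Section~\ref{sec:rt}.

\section{Proof of Theorem~\ref{thm:weighted}}\label{sec:weighted}
Write $m=|V|$, $\kappa=\kappa(W)$, $\omega=\omega_p(W)$, and
\[
s_j=s(j,V\setminus\{j\}),\qquad L_j=\sum_{i\ne j}w_{ij},\qquad M=\frac12\sum_jL_j.
\]
The map $c\mapsto\lceil c(1-w)\rceil$ is monotone, so $s(j,S)\ge s_j\ge1$. Also $s(j,S)\ge p-p\sum_{i\in S}w_{ij}$. Hence
\begin{equation}\label{eq:basic}
\omega\ge p(m-M)\qquad\text{and}\qquad \omega\ge\omega_p(W-j)+1\quad\text{for all }j.
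\end{equation}
If $y$ attains $\kappa$, then $(Wy)_i=1$ on the support of $y$. Therefore $y_i\le1$ and $\kappa=\sum_iy_i$. When $y$ has full support, we put $z_i=1-y_i=\sum_{j\ne i}w_{ij}y_j$, and then
\begin{equation}\label{eq:D}
m-\kappa=\sum_iz_i=\sum_{\{i,j\}}w_{ij}(y_i+y_j)=\sum_iy_iL_i.
\end{equation}

The first lemma adapts the random-ordering proof of the Caro-Wei bound (see~\cite{AS}).

\begin{lemma}\label{lem:random}
If $\kappa$ is attained by a vector $y$ of full support and $s=\min_js_j$, then $\omega\ge p\kappa+\frac s2(m-\kappa)$.
\end{lemma}
\begin{proof}
Order $V$ at random, always choosing the next vertex $i$ from the set $R$ of remaining vertices with probability proportional to $y_i$. Fix $j$. While $j\in R$, let $c$ be the value obtained from $p$ by processing the chosen vertices in order of appearance, and let $a=\sum_{i\notin R}w_{ij}y_i$. Thus $1-a=y_j+\sum_{i\in R\setminus\{j\}}w_{ij}y_i$.

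Consider the process that equals $y_jc$ while $j\in R$, and is frozen at $c(1-a)$ when $j$ is chosen. Its expected increment, multiplied by $\sum_{i\in R}y_i$, is
\[
y_j\big(c(1-a)-y_jc\big)-y_j\sum_{i\in R\setminus\{j\}}y_i\lfloor cw_{ij}\rfloor\ge0.
\]
The process starts at $py_j$. With $\sigma_j=s(j,\{i:i\prec j\})$ and $a_j=\sum_{i\prec j}w_{ij}y_i$, we get $\E[\sigma_j(1-a_j)]\ge py_j$, so $\E\sigma_j\ge py_j+s\E a_j$. Since $\Prob(i\prec j)=y_i/(y_i+y_j)$, equation~\eqref{eq:D} gives
\[
\sum_j\E a_j=\sum_{\{i,j\}}w_{ij}\frac{y_i^2+y_j^2}{y_i+y_j}\ge\frac{m-\kappa}2.
\]
Summing over $j$ completes the proof.
\end{proof}

Restricting to the support of an optimal vector shows that $\omega\ge p\kappa$ for every $W$.

\begin{lemma}\label{lem:small}
Let $0\le\ell<p$. If $m\le t+1$ and $\omega\le pt+\ell$, then $\kappa\le t+F(\ell)$.
\end{lemma}
\begin{proof}
We may assume $\kappa>t$. Then $m=t+1$ and an optimal $y$ has full support. By~\eqref{eq:basic}, $M\ge1-\ell/p$. Put $D=m-\kappa$. For $i\ne j$ we have $y_i+y_j=2-z_i-z_j\ge2-D$, so~\eqref{eq:D} gives $D\ge M(2-D)$. Hence $\kappa-t=1-D\le(1-M)/(1+M)\le F(\ell)$.
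\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Fix $p$ and $t$. Take a counterexample with $\ell$ minimal among the permitted values, and then with $m$ minimal. An optimal $y$ has full support. Write $m=t+k$ and $\kappa=t+x$. Then $x>F(\ell)$, and $k\ge2$ by Lemma~\ref{lem:small}. Lemma~\ref{lem:random} gives $\ell\ge px+(k-x)/2$, so
\[
k<\frac{\ell(2p-2\ell+1)}{2p-\ell}.
\]
The right side is at most $\ell$, so $\ell\ge3$. It is at most $3$ if $p(\ell-3)\le\ell(\ell-2)$. This inequality holds in all permitted cases except $(p,\ell)=(8,5)$, where the right side is $35/11$. Thus $k=2$ or $(p,\ell,k)=(8,5,3)$.

Suppose that all $s_j\ge2$. Then Lemma~\ref{lem:random} gives $\ell\ge(p-1)x+2$. But $(\ell-2)/(p-1)\le F(\ell)$ is equivalent to $p(\ell-4)\le\ell(\ell-3)$, which follows from $p(\ell-3)\le\ell(\ell-2)$ and also holds for $(8,5)$. This contradiction shows that $s_v=1$ for some vertex $v$.

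For every $j$ we have $\omega_p(W-j)\le pt+\ell-1$, and hence $\kappa(W-j)\le t+F(\ell-1)$. This uses Lemma~\ref{lem:small} if $k=2$, and the minimality of $\ell$ otherwise. Since $Wy=\one$, replacing $y_j$ by $0$ and $y_i$ by $y_i+w_{ij}y_j$ lowers the objective by exactly $y_j^2(1-w_{ij}^2)$. Consequently
\begin{equation}\label{eq:del}
y_j^2(1-w_{ij}^2)>F(\ell)-F(\ell-1)\ge\frac1{2p-1}\qquad\text{for all }i\ne j.
\end{equation}
If $y_j\le y_i$, then $y_j\le1/(1+w_{ij})$. So~\eqref{eq:del} implies $w_{ij}<1-1/p$ for all $i\ne j$.

Run the process defining $s_v$ in decreasing order of $w_{iv}$. It ends at $1$. Let $w_1\ge\dots\ge w_r$ be the weights of the steps that change the value. Then $r\ge2$, because $w_1<1-1/p$, and $w_r\ge1/2$, because the last step reaches $1$. If $r=2$ and $c\ge2$ is the intermediate value, then
\begin{equation}\label{eq:two}
1-w_1\le c/p\qquad\text{and}\qquad 1-w_1\le1-w_2\le1/c.
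\end{equation}

\textit{Case 1: $(p,\ell,k)=(8,5,3)$.} Here $F(5)-F(4)=4/33$. By~\eqref{eq:del}, if $w_{ij}$ is at least $1/2$, $2/3$ or $3/4$, then $y_i$ and $y_j$ exceed $2/5$, $3/7$ or $1/2$, respectively. If $r\ge3$, then $(Wy)_v>\frac25\cdot\frac52=1$. If $r=2$ and $c\ge3$, then $(Wy)_v>\frac37\cdot\frac73=1$. If $r=c=2$, then $w_1\ge3/4$ and $(Wy)_v>\frac12\cdot\frac74+\frac12\cdot\frac25>1$. Each possibility contradicts $Wy=\one$.

\textit{Case 2: $k=2$.} We have $L_v\ge3/2-2/p$. This is clear if $r\ge3$. If $r=2$, a convex combination of the two bounds on $1-w_1$ in~\eqref{eq:two} gives
\[
2-w_1-w_2\le\frac2c\cdot\frac cp+\Big(1-\frac2c\Big)\frac1c+\frac1c\le\frac2p+\frac12.
\]
Put $A=M-1+(\ell-1)/p$. Applying the first part of~\eqref{eq:basic} to $W-j$ gives $L_j\le A$ for all $j$. In particular, $A\ge3/2-2/p$. Let $\Delta=\sum_jz_j(A-L_j)\ge0$. By~\eqref{eq:D}, $2-x=2M-\sum_jz_jL_j=2M-A(2-x)+\Delta$, that is,
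\begin{equation}\label{eq:id}
x(1+A)=\frac{2(\ell-1)}p-\Delta.
\end{equation}
Hence $x\le4(\ell-1)/(5p-4)$. This is at most $F(\ell)$ exactly when $p(3\ell-8)\le4\ell(\ell-2)$. The last inequality holds for $p\le8$, as $(\ell-4)^2\ge0$. It also holds for $\ell=p-1$, and for $\ell=3$ and $p\le12$.

It remains to treat $\ell=3$ and $p\ge13$. From $x>3/(2p-3)$ and~\eqref{eq:id} we get
\[
A<\frac53-\frac4p\qquad\text{and}\qquad\Delta<\frac{p-12}{2p(2p-3)}.
\]
Let $T$ consist of three vertices with the largest values of $L_j$. Then $\sum_{j\notin T}L_j\ge2M-3A=2-4/p-A>1/3$. For $j\notin T$ we have $L_j\le M/2$, so $A-L_j\ge(A-1+2/p)/2\ge1/4$. By~\eqref{eq:del}, every entry of $y$ exceeds $1/\sqrt{2p}$, so $z_j\ge L_j/\sqrt{2p}$. Therefore $\Delta>1/(12\sqrt{2p})$, and the two bounds on $\Delta$ give $\sqrt{2p}\,(2p-3)<12(p-12)$. This is false for $p\ge18$, where $\sqrt{2p}\ge6$, and for $13\le p\le17$, where the right side is at most $60$.
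\end{proof}

\section{Polygons in Gaussian space}\label{sec:gauss}
Let $\gamma_d$ be the standard Gaussian measure on $\C^d=\R^{2d}$. A typical vector has length about $\sqrt{2d}$.

\begin{theorem}\label{thm:polygon}
Let $p\ge2$ and $\alpha,\eta,\delta\in(0,1)$, and let $d$ be sufficiently large. Every Borel set $U\subseteq\C^d$ with $\gamma_d(U)\ge\alpha$ contains points
\[
x_a=u+e^{i\phi_a}v\quad(a\in[p]),\qquad\text{where}\quad|u|\le2\eta\sqrt d\quad\text{and}\quad|\phi_a-2\pi a/p|\le\delta.
\]
\end{theorem}

A related colouring theorem, for congruent copies of polygons on spheres of nearly the same radius, is due to P\'alv\"olgyi~\cite{Pal}. We need a density statement, and we need the polygon to lie on a complex line. The freedom in the angles lets us discard the high-degree part of the indicator of $U$. We then express the low-degree part through asymptotically independent Gaussian polynomials. Such a decomposition is due to De and Servedio~\cite{DS}, and Jones~\cite{Jones} gives an ultraproduct treatment. We prove the rotation-invariant version that we need.

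We use the following standard facts; see~\cite{NP}. The space $L^2$ of a standard Gaussian measure is the orthogonal sum of the Wiener chaoses. The $n$-th chaos consists of the degree $n$ polynomials $I_n(\tau)$, where $\tau$ is a real symmetric $n$-tensor.
\begin{itemize}
\item[(G1)] $\E[I_n(\tau)I_n(\tau')]=n!\langle\tau,\tau'\rangle$. The component of $I_r(\sigma)I_{n-r}(\sigma')$ in the $n$-th chaos is $I_n$ of the symmetrization of $\sigma\otimes\sigma'$. If $AA^\intercal$ is the identity, then $I_n(\tau)\circ A=I_n((A^\intercal)^{\otimes n}\tau)$.
\item[(G2)] (Hypercontractivity.) For $2\le s<\infty$, polynomials of degree at most $n$ satisfy $\|P\|_s\le C_{n,s}\|P\|_2$ in every dimension.
\item[(G3)] (Nualart-Peccati, Peccati-Tudor; \cite[Theorems 5.2.7 and 6.2.3]{NP}.) Call an $L^2$-bounded sequence $I_n(\tau_d)$, with $n\ge1$, \emph{flat} if for each $0<r<n$ the operator norm of $\tau_d$, as a map from $r$-tensors to $(n-r)$-tensors, tends to $0$. A vector of finitely many flat sequences whose covariance matrix converges tends in law to a centred Gaussian vector.
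\end{itemize}
The hypothesis in~\cite{NP} is that the contractions of $\tau_d$ tend to $0$. This follows from flatness, since $\|\tau\tau^\intercal\|_{\mathrm{HS}}\le\|\tau\|_{\mathrm{op}}\|\tau\|_{\mathrm{HS}}$. By passing to subsequences, (G3) also holds for limits along an ultrafilter.

\begin{proof}[Proof of Theorem~\ref{thm:polygon}]
Suppose there are counterexamples for infinitely many $d$, with indicator functions $f_d$. All limits in $d$ are taken along a fixed non-principal ultrafilter on these dimensions.

\medskip
\textit{Step 1: Gaussian coordinates.} Consider sequences $P=(P_d)$ of real polynomials on $\R^{2d}$ of bounded degree and bounded $L^2$-norm. Give them the inner product $\lim\E[P_dQ_d]$, and identify sequences at distance $0$. By (G2) they form an algebra, in which multiplication is continuous on elements of bounded degree. This algebra is the orthogonal sum of Hilbert spaces $\mathcal H_n$, the ultraproducts of the $n$-th chaoses.

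For $n\ge1$, let $\mathcal R_n$ consist of the elements of $\mathcal H_n$ orthogonal to all products $QQ'$ with $Q\in\mathcal H_r$, $Q'\in\mathcal H_{n-r}$ and $0<r<n$. By (G1), every element of $\mathcal R_n$ is flat: otherwise its top singular vectors would give a product not orthogonal to it.

Let $\mathcal A$ be the algebra generated by $1$ and all $\mathcal R_n$. Every element of degree at most $n$ is a limit of elements of $\mathcal A$ of degree at most $n$. Indeed, an element of $\mathcal H_n$ is an element of $\mathcal R_n$ plus a limit of sums of top components of products $QQ'$. Such a component differs from $QQ'$ by terms of lower degree, and induction applies to these terms and to $Q$ and $Q'$.

The rotations $P(x)\mapsto P(e^{i\phi}x)$ act isometrically and preserve each $\mathcal R_n$. The orbit of an element of $\mathcal H_n$ spans a finite-dimensional space, because $P(e^{i\phi}x)$ is a trigonometric polynomial in $\phi$ of degree at most $n$.

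Let $f^{(n)}\in\mathcal H_n$ be given by the chaos components of $f_d$. Approximating all the $f^{(n)}$ requires only countably many generators of $\mathcal A$. Adding their rotations, and further elements of $\mathcal R_1$ if necessary, we obtain an orthonormal sequence $G=(G_1,G_2,\dots)$ with $G_j\in\mathcal R_{n_j}$ such that
\begin{itemize}
\item every $f^{(n)}$ is a limit of polynomials in the $G_j$, and
\item the span of $G_1,\dots,G_r$ is rotation-invariant for infinitely many $r$.
\end{itemize}
By (G2) and (G3), the joint moments of the $G_j$ converge to those of independent standard Gaussians. So, for polynomials $R$, the map $R(G)\mapsto R$ is an isometry into $L^2(\R^{\mathbb N})$ with the standard Gaussian measure. Since $\sum_n\|f^{(n)}\|^2\le1$, its extension by continuity sends $\sum_nf^{(n)}$ to a function $\Psi$. For every polynomial $R$ we have $\E[\Psi R]=\lim\E[f_dR(G)]$. Taking $R=1$ gives $\E\Psi\ge\alpha$. Taking squares, and using the density of polynomials in $L^4$, gives $0\le\Psi\le1$.

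\medskip
\textit{Step 2: Positivity in the limit.} Let $g,h$ be independent with law $\gamma_d$, and put
\[
\xi_\phi=\eta g+\sqrt{1-\eta^2}\,e^{i\phi}h.
\]
Each $\xi_\phi$ has law $\gamma_d$. Write $\lambda=\eta^2+(1-\eta^2)e^{i(\phi-\psi)}$. For $P,Q$ in the $n$-th chaos, (G1) gives
\begin{equation}\label{eq:cov}
\E[P(\xi_\phi)Q(\xi_\psi)]=|\lambda|^n\,\E[P(e^{i\arg\lambda}g)Q(g)],\qquad \E[P(\xi_\phi)Q(g)]=\eta^n\,\E[P(g)Q(g)].
\end{equation}
These expectations vanish if $P$ and $Q$ lie in different chaoses.

Fix angles $\phi_1,\dots,\phi_p$. By (G1), the sequences $G_j(g)$ and $G_j(\xi_{\phi_a})$ are flat as polynomials in $(g,h)$. Hence $G(g),G(\xi_{\phi_1}),\dots,G(\xi_{\phi_p})$ converge in finite-dimensional distributions to jointly Gaussian sequences $Z_0,Z_1,\dots,Z_p$, each standard. We claim that there is $c>0$, independent of the angles, with
\begin{equation}\label{eq:pos}
\E\prod_{a=1}^p\Psi(Z_a)\ge c.
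\end{equation}

The set $\Omega=\{\Psi>\alpha/2\}$ has positive measure. By martingale convergence, there are $r$ and a set $K\subseteq\R^r$ of positive measure on which the conditional probability of $\Omega$, given the first $r$ coordinates, is at least $1-1/(2p)$. We may take the span of $G_1,\dots,G_r$ to be rotation-invariant. Let $Z'_a$ denote the first $r$ coordinates of $Z_a$. By~\eqref{eq:cov} and invariance, $(Z'_1,\dots,Z'_p)$ is independent of the later coordinates of each $Z_a$. A union bound gives
\[
\Prob(Z_1,\dots,Z_p\in\Omega)\ge\tfrac12\Prob(Z'_1,\dots,Z'_p\in K).
\]
Write $Z'_a=Y+V_a$, where $Y=(\eta^{n_j}Z_{0,j})_{j\le r}$. The vector $Y$ is a non-degenerate Gaussian whose law does not depend on the angles. By~\eqref{eq:cov}, it is independent of $V=(V_1,\dots,V_p)$. Translation is continuous in $L^1$, so there is $s>0$ such that
\[
\Prob(Y+v_1,\dots,Y+v_p\in K)\ge\tfrac12\Prob(Y\in K)>0\qquad\text{whenever all }|v_a|\le s.
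\]
Finally, $V$ is a centred Gaussian vector in $\R^{rp}$ whose covariance matrix has trace at most $rp$. Thus $\Prob(|V|\le s)$ is at least the standard Gaussian measure of the ball of radius $s/\sqrt{rp}$ in $\R^{rp}$. This proves~\eqref{eq:pos}.

\medskip
\textit{Step 3: Averaging over the angles.} Put $\eps=c/(10p)$ and fix $N>2/\eps^2$. For each $a$, choose a set $\Phi_a$ of $N$ distinct angles within $\delta$ of $2\pi a/p$. For $H\in L^2(\gamma_d)$, let
\[
A_aH=\frac1N\sum_{\phi\in\Phi_a}H(\xi_\phi),\qquad\text{so that}\qquad\|A_aH\|_2\le\|H\|_2.
\]
Let $\lambda_0<1$ be the largest value of $|\lambda|$ for two distinct angles in the same $\Phi_a$. Choose $D$ with $\lambda_0^D\le\eps^2/2$ and $\|\sum_{n>D}f^{(n)}\|\le\eps$. Split $f_d=f_d^{\le D}+f_d^{>D}$ according to chaos degree. By~\eqref{eq:cov},
\[
\|A_af_d^{>D}\|_2^2\le1/N+\lambda_0^D\le\eps^2.
\]
Choose a polynomial $R$ with $\|R-\Psi\|_2\le\eps$, and let $\tilde R$ be its truncation to $[0,1]$. Both $\|\tilde R-\Psi\|_2$ and $\|\tilde R-R\|_2$ are at most $\eps$. We have $\lim\|f_d^{\le D}-R(G)\|_2\le2\eps$, and (G2) and (G3) give $\lim\|R(G)-\tilde R(G)\|_2\le\eps$. Therefore $\lim\|A_af_d-A_a\tilde R(G)\|_2\le4\eps$.

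The functions $f_d$, $\tilde R$ and $\Psi$ take values in $[0,1]$, and $\tilde R$ is continuous. Averaging~\eqref{eq:pos} over $\Phi_1\times\dots\times\Phi_p$ now gives
\[
\lim\E\prod_aA_af_d\ \ge\ \lim\E\prod_aA_a\tilde R(G)-4p\eps\ \ge\ c-5p\eps=c/2.
\]
Also $\Prob(|g|>2\sqrt d)\to0$. So for some $d$ there are $g$ and $h$ with $|g|\le2\sqrt d$ and $A_af_d>0$ for all $a$. Taking $u=\eta g$ and $v=\sqrt{1-\eta^2}\,h$ yields the required points, a contradiction.
\end{proof}

\section{Ramsey-Tur\'an density}\label{sec:rt}
The table lists the values of $\varrho_p(q)$ given by Theorem~\ref{thm:exact} in the range tabulated in~\cite{BBL}. Bold entries were, to our knowledge, not previously determined.
\begin{center}
\begin{tabular}{c|cccccccccc}
$p\backslash q$&5&6&7&8&9&10&11&12&13&14\\\hline
3&1/6&\textbf{1/3}&1/2&6/11&\textbf{3/5}&2/3&11/16&\textbf{5/7}&3/4&16/21\\
4&0&1/8&1/4&\textbf{3/8}&1/2&8/15&4/7&\textbf{8/13}&2/3&15/22\\
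5&&0&1/10&1/5&\textbf{3/10}&\textbf{2/5}&1/2&10/19&\textbf{5/9}&\textbf{10/17}\\
6&&&0&1/12&1/6&1/4&\textbf{1/3}&\textbf{5/12}&1/2&12/23
\end{tabular}
\end{center}

\subsection{$\varrho_p(q)\ge\varrho_p^\star(q)$}
We first describe the construction by finite weighted objects.

\begin{definition}
A \emph{$p$-system} is a finite probability space $X$ with a family of distinguished $p$-tuples, in which repeated entries are allowed. It is \emph{$\alpha$-rich} if every subset of measure at least $\alpha$ contains all entries of a distinguished tuple.

A \emph{$(p,\ell,\alpha)$-pair} consists of two $\alpha$-rich $p$-systems $X,Y$ and a set $B\subseteq X\times Y$ of measure at least $\ell/p-\alpha$ with the following property. If $(x_a)$ and $(y_b)$ are distinguished tuples, $I,J\subseteq[p]$, and $(x_a,y_b)\in B$ for all $a\in I$ and $b\in J$, then $|I|+|J|\le p+\ell$.
\end{definition}

\begin{lemma}\label{lem:pair}
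A $(p,\ell,\alpha)$-pair exists for all $1\le\ell<p$ and $0<\alpha<1$.
\end{lemma}
\begin{proof}
For $\ell\le p/2$, Theorem 1.1 of~\cite{LRSS} gives $K_{p+\ell+1}$-free graphs with two parts of size $n$, with $\alpha_p=o(n)$, and with $(\ell/p-o(1))n^2$ edges between the parts. Take the two parts with uniform measure, distinguish their $p$-cliques, and let $B$ be the set of edges between them.

Now let $\nu=p-\ell<p/2$ and $\zeta=e^{2\pi i/p}$. Write $S(\theta)=\{re^{i\phi}:r\ge0,\ |\phi|\le\theta\}$ and $S=S(\pi\nu/p)$. For every $z\in\C$, at least $\nu$ indices $a\in[p]$ satisfy $\zeta^az\in S$.

Let $\langle x,y\rangle=\sum_jx_j\overline{y_j}$. For independent $x,y$ with law $\gamma_d$, the variable $\langle x,y\rangle/\sqrt d$ converges to a rotation-invariant Gaussian on $\C$. Choose $\delta\in(0,1)$ so small that $T=S(\pi\nu/p+\delta)$ is a convex cone, and its closed $2\delta$-neighbourhood has limiting measure less than $\nu/p+\alpha/2$.

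By Gaussian concentration~\cite{Led}, there is $C\ge1$, independent of $d$, such that the $C$-neighbourhood of any set $U$ with $\gamma_d(U)\ge\alpha/2$ has measure greater than $1-1/p$. This neighbourhood contains all of $\zeta y,\dots,\zeta^py$ for some $y$. So $U$ contains points $y_1,\dots,y_p$ with
\begin{equation}\label{eq:y}
|y_b-\zeta^by|\le C\qquad(b\in[p]).
\end{equation}
Put $\eta=\delta/(2C)$, and take $d$ large enough for Theorem~\ref{thm:polygon} with parameters $\alpha/2,\eta,\delta$.

Partition a large ball in $\C^d$ into finitely many Borel cells, so small that $\langle x,y\rangle/\sqrt d$ varies by at most $\delta$ on each product of two cells. Let $X$ and $Y$ be two copies of the set of cells, with normalized Gaussian measure. In $X$, distinguish the tuples of cells that contain points $x_1,\dots,x_p$ as in Theorem~\ref{thm:polygon}. In $Y$, distinguish those that contain points as in~\eqref{eq:y}. Both systems are $\alpha$-rich.

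Put a pair of cells in $B$ if $\langle x,y\rangle/\sqrt d$ is at distance more than $\delta$ from $T$ throughout their product. On any other pair of cells it stays within $2\delta$ of $T$. Hence $B$ has measure at least $\ell/p-\alpha$ when $d$ and the ball are large.

Consider two distinguished tuples, with points $x_a=u+e^{i\phi_a}v$ and $y_b$. Call $b$ \emph{good} if $\langle u,\zeta^by\rangle\in S$. At least $\nu$ indices are good. For any $b$, at least $\nu$ indices $a$ satisfy $\zeta^a\langle v,y_b\rangle\in S$, and hence $e^{i\phi_a}\langle v,y_b\rangle\in T$. For a good $b$ and such an $a$, write
\[
\langle x_a,y_b\rangle=\langle u,\zeta^by\rangle+e^{i\phi_a}\langle v,y_b\rangle+\langle u,y_b-\zeta^by\rangle.
\]
The first two terms lie in the convex cone $T$, and so does their sum. The third has modulus at most $2\eta C\sqrt d=\delta\sqrt d$. So the corresponding pair of cells is not in $B$.

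Suppose now that all pairs indexed by $I\times J$ are in $B$. If $J$ contains a good index, then $|I|\le p-\nu=\ell$. Otherwise $|J|\le\ell$. In both cases $|I|+|J|\le p+\ell$.
\end{proof}

Systems are converted into graphs by the usual deletion argument for hypergraphs of large girth.

\begin{lemma}\label{lem:realize}
Let $X$ be an $\alpha$-rich $p$-system with measure $\mu$. For large $n$ there are an $n$-vertex graph $H$ and a map $\pi:V(H)\to X$ such that $|\pi^{-1}(x)|=(\mu(x)+o(1))n$ for all $x$, and $\alpha_p(H)\le3\alpha n$. Moreover, every clique of order at least two lies in a set $\{v_1,\dots,v_p\}$ for which $(\pi(v_1),\dots,\pi(v_p))$ is distinguished.
\end{lemma}
\begin{proof}
Fix $\pi$ with the stated fibre sizes. Select each $p$-set that maps to a distinguished tuple independently, with probability $n^{1-p}\log n$. If $|U|\ge2\alpha n$, then the points $x$ with $|U\cap\pi^{-1}(x)|\ge\alpha n/(2|X|)$ have total measure at least $\alpha$. So $U$ contains $\Omega(n^p)$ eligible sets, and none is selected with probability $e^{-\Omega(n\log n)}$. With high probability, every such $U$ therefore contains a selected set.

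The expected number of Berge cycles of length two or three is $O(\log^3n)$. Discard the selected sets in these cycles, which together cover $o(n)$ vertices with high probability. Form $H$ by placing a clique on each remaining set. Then $\alpha_p(H)\le3\alpha n$. As no short cycles remain, every clique of order at least two lies in one of these sets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Write $q=pt+\ell+1$ and $\kappa=t+F(\ell)$. Applied to a one-point system, Lemma~\ref{lem:realize} gives $K_{p+1}$-free graphs in which $\alpha_p$ is at most a $3\alpha$ fraction of the order. If $\ell=0$, join $t$ such graphs of equal order completely.

For $\ell\ge1$, take a $(p,\ell,\alpha)$-pair. Apply Lemma~\ref{lem:realize} to its two systems, on sets $V_0$ and $V_1$ of size $pn/((2p-\ell)\kappa)$ each, up to rounding. Join $V_0$ to $V_1$ according to $B$. A clique with at least two vertices in each set has order at most $p+\ell$, by the definition of a pair. Any other clique in $V_0\cup V_1$ has order at most $p+1$.

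Add $t-1$ of the $K_{p+1}$-free graphs, each of order $n/\kappa$, joined completely to each other and to $V_0\cup V_1$. The resulting $n$-vertex graph is $K_q$-free and has $\alpha_p\le3\alpha n$. Its density of non-edges is at most
\[
\frac{t-1}{\kappa^2}+\frac{p^2(4-2\ell/p)}{(2p-\ell)^2\kappa^2}+\alpha+o(1)=\frac1\kappa+\alpha+o(1).
\]
Letting $\alpha\to0$ finishes the proof.
\end{proof}

\subsection{Matching upper bounds}
The following reduction is essentially that of~\cite[Section 5]{LRSS} and~\cite[Section 4]{BBL}. We include a proof in our notation.

\begin{lemma}\label{lem:reduce}
If $\kappa(W)\le K$ for every weighted clique $W$ with $\omega_p(W)<q$, then $\varrho_p(q)\le1-1/K$.
\end{lemma}
\begin{proof}
Fix a small $\eps>0$, and put $\beta=(2^{-p-1}\eps)^q$ and $\eps'=\beta/(2q)$. Let $G$ be a large $K_q$-free graph on $n$ vertices with $\alpha_p(G)/n$ sufficiently small. Take an $\eps'$-regular partition into at least $1/\eps$ clusters $V_i$. We may assume $\alpha_p(G)<\beta|V_i|/2$.

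For regular pairs of density greater than $\eps$, put $w_{ij}=1-d(V_i,V_j)+\eps$. Put $w_{ij}=1$ in all other cases, including $i=j$. Let $\mu$ be the minimum of $\sum w_{ij}x_ix_j$ over probability vectors $x$. The uniform vector shows that $2e(G)/n^2\le1-\mu+O(\eps)$.

As in~\cite{MS}, take a minimizer of smallest support. If $w_{ij}=1$ for distinct $i,j$ in the support, the form is affine under shifting weight between $i$ and $j$, and one of them could be removed. So the support induces a weighted clique $W$ with $\kappa(W)=1/\mu$. It suffices to show that $\omega_p(W)<q$.

Suppose otherwise. Every vertex contributes at least $1$ to $\omega_p$, so we may assume that $W$ has at most $q$ vertices. Fix an order attaining $\omega_p(W)$, and treat the clusters from last to first. In each untreated cluster we maintain a set $V_i'$ of common neighbours of the vertices chosen so far, with $|V_i'|\ge\beta|V_i|$. Initially $V_i'=V_i$.

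When $j$ is treated, regularity shows that at least half of the vertices of $V_j'$ have at least $(1-w_{ij}+\eps/2)|V_i'|$ neighbours in $V_i'$ for every $i\prec j$. Choose a $p$-clique $Q$ among them. Go through the indices $i\prec j$ in an order attaining $s(j,\{i:i\prec j\})$. If currently $|Q|=c$, then by averaging at least $\eps|V_i'|/2$ vertices of $V_i'$ have more than $c(1-w_{ij})$ neighbours in $Q$. Hence some subset of $Q$ of size $\lceil c(1-w_{ij})\rceil$ has at least $2^{-p-1}\eps|V_i'|$ common neighbours in $V_i'$. Replace $Q$ by this subset, and $V_i'$ by these neighbours.

Each $V_i'$ shrinks at most $q$ times, so the size condition is maintained. The final sets $Q$ together form a clique of order $\omega_p(W)\ge q$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
For $q=pt+\ell+1$, the listed residues correspond to $\ell\in\{p-1,0,1,2,3\}$. Theorem~\ref{thm:weighted} and Lemma~\ref{lem:reduce} give $\varrho_p(q)\le\varrho_p^\star(q)$, and Theorem~\ref{thm:lower} gives the reverse inequality.
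\end{proof}

\subsection{$\varrho_p(q)=1-p/q+o(1)$}
The construction here uses products of pairs. Products of Bollob\'as-Erd\H os graphs were used earlier in~\cite{BL,LRSS}.

\begin{lemma}\label{lem:product}
Let $1\le\ell<r$, $k\ge2$ and $\sigma=\ell/r$. If $q>k+(p+r^{k-1})/(1-\sigma)$, then $\varrho_p(q)\ge\sigma(1-1/k)$.
\end{lemma}
\begin{proof}
Suppose that a system $X$ is $\alpha$-rich and a system $X'$ is $\alpha2^{-|X|}$-rich. Then every $U\subseteq X\times X'$ of measure at least $2\alpha$ contains a product of two distinguished tuples. Indeed, the points of $X'$ whose fibre has measure at least $\alpha$ have total measure at least $\alpha$. Among them, a set of measure at least $\alpha2^{-|X|}$ shares a single fibre.

For the pairs $\{i,j\}\subseteq[k]$ in turn, choose $(r,\ell,\alpha_{ij})$-pairs $(X_{ij},X_{ji},B_{ij})$. Here each $\alpha_{ij}\le\alpha$ is sufficiently small in terms of the earlier choices. By the previous paragraph, every subset of $X_i=\prod_{j\ne i}X_{ij}$ of measure at least $2^k\alpha$ contains a product of distinguished tuples, indexed by $[r]^{k-1}$. Turn each such product into a $p$-tuple by listing every index at most $\lceil p/r^{k-1}\rceil$ times. This makes $X_i$ a $2^k\alpha$-rich $p$-system.

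Apply Lemma~\ref{lem:realize} to each $X_i$ on a set $V_i$ of size $n/k$, and join $V_i$ to $V_j$ according to $B_{ij}$. The graph has $\alpha_p\le3\cdot2^k\alpha n$ and density at least $(\sigma-\alpha)(1-1/k)-o(1)$.

Consider a clique, and discard the at most $k$ vertices of it that are alone in their parts. What remains in $V_i$ lies in one tuple. Let $r\theta_{ij}$ be the number of indices it uses in the factor $X_{ij}$. Then $0\le\theta_{ij}\le1$ and $\theta_{ij}+\theta_{ji}\le1+\sigma$, and the clique has order at most
\[
k+(p+r^{k-1})\sum_i\prod_{j\ne i}\theta_{ij}.
\]
The sum is non-decreasing and affine in each pair $(\theta_{ij},\theta_{ji})$. It is therefore maximized with every pair equal to $(1,\sigma)$ or $(\sigma,1)$. It then equals $\sum_i\sigma^{d_i}$, where the $d_i$ are the out-degrees of a tournament. Any $j$ out-degrees sum to at least $\binom j2$, so $(d_i)$ is majorized by $(0,1,\dots,k-1)$. By convexity, $\sum_i\sigma^{d_i}\le1+\sigma+\dots+\sigma^{k-1}<1/(1-\sigma)$. The graph is thus $K_q$-free, and we let $\alpha\to0$.
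\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Lemma~\ref{lem:reduce} and the inequality $\omega_p(W)\ge p\kappa(W)$ give $\varrho_p(q)\le1-p/(q-1)$, a bound first proved in~\cite{EHSSS}.

For the lower bound, fix an integer $r\ge\max\{2,3/\eps\}$. Let $\ell$ be the largest integer with $\sigma=\ell/r\le1-p/q-1/r$. If $\ell\le0$, then $1-p/q<2/r$ and there is nothing to prove. Otherwise $q(1-\sigma)\ge p+q/r>p+r^{r-1}+r$ for large $p$. Lemma~\ref{lem:product} with $k=r$ gives $\varrho_p(q)\ge\sigma(1-1/r)\ge1-p/q-3/r$.
\end{proof}

\end{document}
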